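\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\G}{{\cal G}}
\newcommand{\CC}{{\cal C}}
\newcommand{\M}{{\cal M}}
\newcommand{\V}{{\cal V}}
\newcommand{\U}{{\cal U}}
\newcommand{\XX}{{\cal X}}
\newcommand{\FF}{{\cal F}}
\newcommand{\RR}{{\cal R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\e}{{\bf e}}
\newcommand{\bm}{{\bf m}}
\newcommand{\ad}{{\rm ad}\,}
\newcommand{\im}{{\rm im}\,}
\newcommand{\pr}{{\rm pr}}
\newcommand{\SF}{{\rm SF}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\sw}{{\rm sw}}
\newcommand{\su}{{\rm su}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
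\newcommand{\proof}{\textbf{Proof\ }}
\newcommand{\qed}{\mbox{qed.}}

\begin{document}

\title{An integer Casson/Seiberg-Witten invariant for every compact Lie group and every closed 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Lim obtained an integer invariant of integral homology 3-spheres by cancelling the spectral flow obstruction of $SU(3)$-Casson theory against that of $U(2)$-Seiberg-Witten theory. We carry out such a cancellation for every compact Lie group $G$ and every closed oriented 3-manifold with a spin structure. We count those solutions of the adjoint Seiberg-Witten equations, flat connections included, which are fixed up to gauge by the phase rotation of the spinor. The count lies in the free abelian group on the conjugacy classes of closed subgroups of $G$, and it can be computed from a non-degenerate perturbation of any size. For $SU(n)$ we determine all the counter-terms and evaluate the invariant on the Poincar\'e sphere. For $n=3$ we recover Lim's invariant up to a polynomial in Casson's.
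\end{abstract}

\setlength{\parskip}{6pt}

\section{Introduction}

Casson's invariant \cite{AM} counts with signs the irreducible $SU(2)$-representations of the fundamental group of an oriented integral homology 3-sphere (ZHS). Taubes \cite{taubes} turned it into a count of perturbed flat connections. If the group is enlarged, or the manifold has homology, irreducible solutions can be born from reducible ones as the perturbation varies. The count must then be repaired by counter-terms at the reducibles. Walker \cite{walker} did this for $SU(2)$ and rational homology spheres. A program for all semisimple groups was announced by Cappell-Lee-Miller \cite{CLM1} and carried out by Curtis \cite{curtis} for $SO(3)$, $U(2)$, $Spin(4)$ and $SO(4)$.

\subsection{The spectral flow obstruction}

In gauge theory the natural counter-term is a function of the spectral flow of a twisted signature operator, and this spectral flow is not gauge invariant. For $SU(3)$ and a ZHS several remedies are known. Boden-Herald \cite{BH} subtract the Chern-Simons invariant of a nearby flat connection, which gives a real number and requires small perturbations. Boden-Herald-Kirk \cite{BHK} obtain an integer, again for small perturbations. Cappell-Lee-Miller \cite{CLM2} allow large ones by bringing in the Floer complex. Lim \cite{lim} adds twice the count of $U(2)$-Seiberg-Witten (SW) solutions, whose Dirac operator has the opposite ambiguity. His invariant $\tau$ is an integer, allows large perturbations, and needs only the non-degenerate moduli spaces, spectral flows and Atiyah-Patodi-Singer (APS) invariants.

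For $n\ge4$ the strongest result known to us is that of Bai-Zhang \cite{BZ}; see also \cite{bai}. They construct complex valued $SU(n)$-Casson invariants of a ZHS using small perturbations. Their weights are defined by induction and written out for $n=4$. They observe that the analogous finite dimensional count takes values in the free abelian group on conjugacy classes of closed subgroups. The obstruction prevents their invariants from lifting to this group, and they raise the possibility of invariants with values in it or in $\Z$.

\subsection{Adjoint Seiberg-Witten and $G$-Casson}

We remove the restrictions on the group and on the manifold and keep all the features of Lim's theorem. The precise statement is Theorem~\ref{main}.

\textit{For every compact Lie group $G$, every closed oriented spin 3-manifold $Y$ and every principal $G$-bundle $P\to Y$, the obstruction can be cancelled on all strata at once. The result is an invariant in the free abelian group on the conjugacy classes of closed subgroups of $G$. It is a finite sum over a non-degenerate moduli space of flat connections and monopoles, for a perturbation of any size. The counter-terms are made from spectral flows and a single APS term.}

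There are three ingredients. The first is to take the spinor in $S\otimes\ad P$, where $S$ is the spinor bundle. The bundles $\Lambda^0\oplus\Lambda^1$ and $S$ are real Clifford modules of rank 4 and of opposite type. The sum of the signature and Dirac operators can therefore be made invertible by a mass term, for all connections simultaneously. Spectral flow measured from this massive operator has no gauge ambiguity.

The second concerns compactness. The quadratic term in the adjoint equations has non-trivial zeros, so the usual a priori bound fails; see \cite{DW} for the difficulties in counting solutions of such equations. However, a circle acts by rotating the phase of the spinor, and an Euler characteristic only sees the fixed points of a circle action. At a fixed gauge orbit the spinor is nilpotent, and this restores the bound. For $SU(3)$ the fixed locus contains two copies of $U(2)$-SW theory, which explains Lim's factor of 2.

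The third is to take the counter-terms in tom Dieck's Euler ring, where representations define units. This treats all stabilizers uniformly, and no classification of bifurcations is needed.

For $G=SU(n)$ one coefficient of the invariant is an integer $\tau_n(Y)$ in which each irreducible perturbed flat connection counts $\pm1$. All its counter-terms are determined by one functional equation (Proposition~\ref{quiver}). On the Poincar\'e sphere $\tau_n>0$ for every $n$, and $\tau_2,\dots,\tau_5=3,13,76,511$ (Proposition~\ref{poincare}). On a ZHS, $\tau_3-\tau$ is a polynomial in Casson's invariant (Proposition~\ref{compare}). As in Lim's theorem, monopoles are part of the count, so we do not claim an invariant of flat connections alone.

Several ideas are borrowed. The cancellation against a Dirac operator and the class of perturbations are from \cite{lim}. Equivariant spectral flow is used as an index in \cite{BZ}. The adjoint monopole equations and their circle action are familiar in four dimensional physics \cite{LL,MM}, and Tanaka-Thomas \cite{TT} define Vafa-Witten invariants from the compact fixed locus of a non-compact moduli space. The finite dimensional counting is a version of the equivariant degree for gradient and orthogonal maps \cite{geba,IV,GR}; we prove the form that we need.

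In \S\ref{basics} we set up the equations and prove compactness and transversality. \S\ref{definition} defines the invariant and \S\ref{proof} proves the main theorem. \S\ref{sun} treats $SU(n)$.

\section{Adjoint Seiberg-Witten theory}\label{basics}

\textbf{Standing Convention} \textit{$Y$ is a closed connected oriented 3-manifold with spin structure $\mathfrak s$ and metric $g$. $G$ is a compact Lie group with an invariant inner product on $\g$, and $P\to Y$ is a principal $G$-bundle. Tensor products and inner products are real unless stated otherwise. Orthogonality of sections refers to $L^2$.}

\subsection{The Equations}

Clifford multiplication $\rho$ on $S$ is normalized by $\rho(e_1)\rho(e_2)\rho(e_3)=1$ for oriented orthonormal frames. Put $\V=(\Lambda^1\oplus S)\otimes\ad P$. Let $\CC$ be the affine space over $L^2_2(\V)$ of pairs $x=(A,\Phi)$, where $A$ is a connection on $P$ and $\Phi$ is a section of $S\otimes\ad P$. An element $a\in\Lambda^1\otimes\ad P$ acts on spinors by Clifford multiplication and Lie bracket. Define $\mu$ by $\ip{\mu(\Phi)}{a}=\frac12\ip{\rho(a)\Phi}{\Phi}$. We study the zeros of
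\begin{equation}
\XX(A,\Phi)=(*F_A+\mu(\Phi),\,D_A\Phi),
\end{equation}
the gradient of the Chern-Simons-Dirac function.

Let $\G$ be the group of $L^2_3$ gauge transformations, with infinitesimal action $\delta_x\gamma=(d_A\gamma,-[\gamma,\Phi])$. The circle acts on $\Phi$ through the complex structure of $S$, and we put $\hat\G=\G\times S^1$. The stabilizers of $x$ in $\G$ and $\hat\G$ are written $H_x$ and $\hat H_x$. Evaluation at a point identifies $H_x$ with a closed subgroup of $G$, up to conjugacy.

By an \textit{orthogonal field} for an isometric group action we mean an equivariant $C^1$ vector field which is everywhere orthogonal to the orbits. A zero is \textit{non-degenerate} if the kernel of the derivative is the tangent space to the orbit. The field $\XX$ is orthogonal for $\hat\G$.

\subsection{Balanced Configurations}

Call $x$ \textit{balanced} if its $\G$-orbit is $S^1$-invariant, that is, if $\hat H_x\to S^1$ is onto. This is a closed condition because $\CC/\G$ is Hausdorff. It says that there is a section $\zeta$ of $\ad P$ with
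\begin{equation}\label{balanced}
d_A\zeta=0,\qquad[\zeta,\Phi]=i\Phi .
\end{equation}
Every $(A,0)$ is balanced. For $SU(n)$, (\ref{balanced}) means that the rank $n$ bundle has a parallel grading and that $\Phi$ raises degrees by one.

\begin{lemma}\label{proper}
There is $c_0>0$ such that $|\mu(\Phi)|\ge c_0|\Phi|^2$ pointwise for all balanced $(A,\Phi)$.
\end{lemma}

\proof At each point $\Phi$ lies in the closed cone of vectors in $\C^2\otimes\g$ whose $G$-orbit is $S^1$-invariant. By homogeneity it suffices to show that $\mu$ vanishes on this cone only at $0$. Write $\Phi=(a,b)$ with $a,b\in\g_\C$. Put $a^*=-\bar a$ and use the Hermitian product on $\g_\C$. The equation $\mu(\Phi)=0$ reads
\[
[a,a^*]=[b,b^*],\qquad[a,b^*]=0 .
\]
By the Jacobi identity $[[b,b^*],a]=[[b,a],b^*]$. Hence
\[
|[a,a^*]|^2=\ip{[[b,b^*],a]}{a}=-|[b,a]|^2 ,
\]
so $[a,a^*]=[b,b^*]=0$. If $[\zeta,a]=ia$ then $i|a|^2=\ip{\zeta}{[a,a^*]}=0$. Likewise $b=0$. \qed

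\subsection{Admissible Perturbations}

An \textit{admissible perturbation} is a field $\pi\colon\CC\to L^2_2(\V)$, orthogonal for $\hat\G$, such that
\[
|\pi|=\sup_{(A,\Phi)}\|\pi(A,\Phi)\|_{L^2_{2,A}}<\infty .
\]
Here the Sobolev norm is formed with $\nabla_A$. No smallness is assumed. Put $\XX_\pi=\XX+\pi$, and let $\M_\pi$ be the set of $\G$-orbits of \textit{balanced} zeros of $\XX_\pi$. Call $\pi$ \textit{non-degenerate} if every balanced zero is non-degenerate. The other zeros are not constrained.

\subsection{Compactness}

\begin{prop}\label{compact}
Let $x_i$ be a balanced zero of $\XX_{\pi_i}$ for the metric $g_i$, where the $g_i$ converge smoothly and $|\pi_i|$ is bounded. After gauge transformations a subsequence converges in $L^2_2$. In particular $\M_\pi$ is compact.
\end{prop}

\proof By the Kato and Sobolev inequalities $\pi_i=(k,l)$ is bounded in $L^\infty$. Our convention gives $D_A^2=\nabla_A^*\nabla_A+\frac14{\rm scal}-\rho(*F_A)$. At a zero, therefore,
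\begin{equation}\label{weitz}
\|\nabla_A\Phi\|^2+2\|\mu(\Phi)\|^2=\|l\|^2-2\ip{k}{\mu(\Phi)}-\tfrac14\int_Y{\rm scal}\,|\Phi|^2 .
\end{equation}
By Lemma~\ref{proper} this bounds $\|\Phi\|_{L^4}$ and $\|\nabla_A\Phi\|_{L^2}$, and hence $\|F_A\|_{L^2}$. Uhlenbeck's theorem \cite{uhl} gives Coulomb gauges on balls of a fixed radius in which $x_i$ is bounded in $L^2_1$. In these gauges the equations are elliptic with quadratic non-linearity. Bootstrapping gives interior bounds in $L^3_1$, $L^4_1$, $L^2_2$ and $L^2_3$, the last two using the bound on $|\pi_i|$. The local gauges patch in the usual way, and $L^2_3\subset L^2_2$ is compact. \qed

\subsection{Finite Dimensional Models}\label{charts}

Let $x$ be a balanced zero of $\XX_{\pi_0}$. Write $H,\hat H$ for its stabilizers and $\h,\hat\h$ for their Lie algebras. Put $X=\ker\delta_x^*$. Since $\hat\G x=\G x$, a small ball in $x+X$ is a slice for $\hat\G$.

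Let $v\in X$ be small and let $s\in X$ be orthogonal to $\hat\h v$. There is a unique $u\perp\h$ such that $s+\delta_xu$ is orthogonal to the orbit through $x+v$. Indeed, orthogonality to $\hat\h v\subset X$ is automatic. Orthogonality to $\delta_{x+v}(\h^\perp)$ is a linear equation for $u$ whose operator is close to $\delta_x^*\delta_x$. Thus $\pr_X$ identifies orthogonal fields near the orbit of $x$ with $\hat H$-orthogonal fields on the slice, and it preserves zeros. The same holds for slices in finite dimensions.

Put $\FF_\pi(v)=\pr_X\XX_\pi(x+v)$. The compression of $*d_A\oplus D_A$ to $X$ is self-adjoint with compact resolvent, and $d\FF_{\pi_0}(0)\colon L^2_2\to L^2_1$ is a compact perturbation of it. Let $N\subset X$ be the sum of its eigenspaces with eigenvalues in a large interval about $0$. Then the compression of $d\FF_{\pi_0}(0)$ to $N^\perp\subset X$ is invertible.

The implicit function theorem gives an arbitrarily small box
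\[
B=\{n+w:\ n\in N,\ w\in N^\perp,\ |n|\le r,\ \|w\|_{L^2_{2,A}}\le r'\}
\]
with the following property. For all $\pi$ which are $C^1$-close to $\pi_0$ on $x+B$, and all $|n|\le r$, the equation $\pr_{N^\perp}\FF_\pi(n+w)=0$ has exactly one solution $w_\pi(n)$ in the box, and its norm is less than $r'/2$. Define
\begin{equation}
F_\pi(n)=\FF_\pi(n+w_\pi(n))\in N .
\end{equation}
This is an orthogonal field for $\hat H$, because $\ip{F_\pi(n)}{\gamma n}=\ip{\FF_\pi(n+w)}{\gamma(n+w)}=0$ for $\gamma\in\hat\h$. Its zero orbits correspond to those of $\XX_\pi$ in the tube $U=\hat\G(x+B)$. The correspondence preserves stabilizers and non-degeneracy. We call these data a \textit{chart}, and $U'=\hat\G(x+\frac12B)$ its \textit{inner tube}.

By compactness the interiors of finitely many inner tubes $U'_j$ cover $\M_{\pi_0}$. Say that $\pi$ is \textit{near} $\pi_0$ if $|\pi-\pi_0|$ is small and $d(\pi-\pi_0)$ is uniformly small on $\bigcup U_j$, as an operator on $L^2_{2,A}$. By Proposition~\ref{compact} the $U_j'$ then cover $\M_\pi$ too.

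\subsection{Abundance of Perturbations}

A non-degenerate zero orbit is \textit{stable}: it persists uniquely, with the same stabilizer, under $C^1$-small changes of an orthogonal field. To see this, apply the inverse function theorem on a slice and note that the unique zero must be fixed by the stabilizer. In particular non-degeneracy of $\pi$ is an open condition, and it makes $\M_\pi$ finite.

The next lemma follows Wasserman's argument for invariant functions \cite{was}.

\begin{lemma}\label{dense}
Let $F$ be an orthogonal field on an open subset of a representation $N$ of a compact Lie group $J$, and let $C$ be a compact invariant subset. There are arbitrarily $C^1$-small orthogonal fields $\sigma$, supported arbitrarily near $C$, such that all zeros of $F+\sigma$ in $C$ are non-degenerate.
\end{lemma}

\proof By induction we may assume the lemma for proper closed subgroups of $J$. Let $\beta$ be an invariant cut-off equal to $1$ near $C$. The field $F$ is tangent to the fixed space $N^J$. By Sard's theorem, after adding $\beta v$ for a small generic $v\in N^J$, its restriction to $N^J$ has finitely many zeros in $C$, all regular. Adding $\varepsilon\beta(1-\pr_{N^J})$ does not move these zeros, and it makes them non-degenerate for small $\varepsilon\ne0$.

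The remaining degenerate zeros in $C$ form a compact set disjoint from $N^J$. Cover it by finitely many tubes about orbits with smaller stabilizer, and apply the inductive hypothesis on their slices in turn. By stability each step can be made so small that it preserves what was achieved before. \qed

\begin{prop}\label{abundance}
For any admissible $\pi_0$ there is an admissible $\sigma$, with $|\sigma|$ and $\sup_\CC\|d\sigma\|$ arbitrarily small, such that $\pi_0+\sigma$ is non-degenerate.
\end{prop}

\proof In one chart apply Lemma~\ref{dense} to $F_{\pi_0}$ with $C=\{|n|\le r/2\}$, obtaining $\bar\sigma$. Let $\beta(w)$ be an invariant cut-off supported in $\|w\|<r'$ and equal to $1$ for $\|w\|\le r'/2$. The field $\beta(w)\bar\sigma(n)$ on the slice defines an admissible $\sigma$ supported in the tube, and $F_{\pi_0+\sigma}=F_{\pi_0}+\bar\sigma$. So all balanced zeros in the inner tube become non-degenerate. Treat the charts in turn, using stability. \qed

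\section{Definition of the Invariant}\label{definition}

\subsection{The Euler Ring}

For a compact Lie group $H$ let $\U(H)$ be the free abelian group on symbols $[H/J]$, one for each conjugacy class of closed subgroups. For a semialgebraic $H$-set $Z$ put
\[
\chi_H(Z)=\sum_{(J)}\chi_c(Z_{(J)}/H)\,[H/J].
\]
Here $Z_{(J)}$ is the set of points of orbit type $(J)$ and $\chi_c$ is the Euler characteristic with compact supports.

We use the following facts \cite[IV.1]{dieck}. $\U(H)$ is a commutative ring with unit $[H/H]$ and $\chi_H(Z\times Z')=\chi_H(Z)\chi_H(Z')$. For $J\subset H$ there is a ring homomorphism $\Res$ with $\Res\,\chi_H(Z)=\chi_J(Z)$. The additive map $\Ind_J^H[J/J']=[H/J']$ satisfies $\Ind(\Res(a)b)=a\,\Ind(b)$. We also use that the $\chi_c$ of a space with a torus action equals that of the fixed set.

For a real representation $V$ put $\e(V)=\chi_H(V)$. Then $\e(V\oplus V')=\e(V)\e(V')$ and $\e(\R)=-1$.

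\begin{lemma}\label{unit}
Let $V$ be a complex representation of $H$. Then $1-\e(V)$ is nilpotent, and it is zero if $\h$ acts trivially on $V$.
\end{lemma}

\proof Let $\Sigma\subset V$ be the unit sphere, so that $(1-\e(V))^k=\chi_H(\Sigma^k)$. The torus $T^k$ acts freely on $\Sigma^k$ and commutes with $H$. Suppose it preserves the $H$-orbit of some point $p$. Let $\bar H$ be the image of $H$ in $GL(V)$. Then the subgroup $\{h\in\bar H:hp\in T^kp\}$ maps onto $T^k$, so $k\le\dim\bar H$. For larger $k$ there is no fixed orbit, and $\chi_H(\Sigma^k)=0$. \qed

For real $V$ we have $\e(V)^2=\e(V\otimes\C)$. So $\e(V)$ is a unit (compare \cite{GR}), and $\e$ extends to virtual representations. Moreover $\e(V)^{2k}$ is polynomial in $k\in\Z$, and $\e(V)^2=1$ if $\h$ acts trivially.

\subsection{The Floer-Taubes Operator and Spectral Flow}

Let $K_A(u,a)=(d_A^*a,\,d_Au+*d_Aa)$, and put $Q_A=K_A\oplus D_A$ on $(\Lambda^0\oplus\Lambda^1\oplus S)\otimes\ad P$. At a zero $x$ of $\XX_\pi$ define
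\begin{equation}
L_x=\begin{pmatrix}-1&\delta_x^*\\ \delta_x&d\XX_\pi(x)\end{pmatrix}\colon L^2_2\to L^2_1 .
\end{equation}
It differs from $Q_A$ by a compact operator. The derivative $d\XX_\pi(x)$ vanishes on $\im\delta_x$ and has range orthogonal to $\im\delta_x$. So at a balanced zero $L_x$ is invertible exactly when $x$ is non-degenerate. The entry $-1$ makes the Lie algebra of the stabilizer count as negative.

Call an $H$-equivariant operator $T$ \textit{$H$-symmetric} if $\ip{Tv}{\gamma v}=0$ for all $v$ and all $\gamma\in\h$. The derivative of an orthogonal field at a zero has this property for the stabilizer, and so $L_x$ is $H_x$-symmetric. Polarization shows that such a $T$ is symmetric on each isotypic component on which $\h$ acts non-trivially.

In finite dimensions put $\e(T)=\e(V^-)$, where $V^-$ is the sum of the generalized eigenspaces of $T$ for negative real eigenvalues. This is locally constant on invertible $H$-symmetric operators. Indeed the signature is constant on the symmetric components. On the other components Lemma~\ref{unit} shows that only signs of determinants matter.

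Now let $H$ fix $A$. Let $T_0,T_1\colon L^2_2\to L^2_1$ be invertible $H$-symmetric operators which differ from $Q_A$ by compact operators, and join them by a segment. To each of the finitely many real irreducibles $V$ which occur we attach a number $s_V$.
\begin{itemize}
\item If $\h$ acts non-trivially on $V$, then $s_V\in\Z$ is the spectral flow on the $V$-component, in multiples of $V$, with upward crossings positive. The operators are self-adjoint there. This is because a compact symmetric operator $L^2_2\to L^2_1$ is compact $L^2_1\to L^2$, by duality and interpolation.
\item If $\h$ acts trivially and $V$ has real type, then $s_V\in\Z/2$ is the parity of the path on $\Hom_H(V,\cdot)$, given by orientation transport in the determinant line.
\item Otherwise $s_V=0$.
\end{itemize}
Define $\e(T_0,T_1)=\prod_V\e(V)^{-s_V}$. The usual properties of spectral flow and parity give the following.

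(S1) $\e(T_0,T_2)=\e(T_0,T_1)\e(T_1,T_2)$. Also $\e(T_0,T_1)$ is constant under deformations, of the metric too, which keep $T_0$ and $T_1$ invertible.

(S2) Let $N$ be a finite dimensional invariant subspace such that all operators of the segment have invertible compression to $N^\perp$. Then $\e(T_0,T_1)=\e(\bar T_1)\e(\bar T_0)^{-1}$, where $\bar T_i$ is the Schur complement on $N$.

A large sum of eigenspaces of $Q_A$ is such an $N$. Hence $\e(T_0,T_1)$ is compatible with restriction to closed subgroups.

\subsection{Cancelling the Obstruction}

The operator $K_A$ is the Dirac operator of the Clifford multiplication
\[
\rho'(e)(u,a)=(-\ip{e}{a},\ ue+*(e\wedge a)).
\]
Choose a section $\psi$ of $S$ of unit length. Define an isometry $j\colon\Lambda^0\oplus\Lambda^1\to S$ by $j(u,a)=u\psi-\rho(a)\psi$. Our convention gives $\rho(e)\rho(a)=-\ip{e}{a}-\rho(*(e\wedge a))$, and therefore $j\rho'(e)=-\rho(e)j$. So the symmetric involution
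\[
\Gamma=\begin{pmatrix}0&j^{-1}\\ j&0\end{pmatrix}
\]
anticommutes with the symbol of $Q_A$. We let $\Gamma$ act trivially on $\ad P$, so it commutes with $\G$.

\begin{lemma}\label{mass}
There is $M_0$ such that $R_A=Q_A+M\Gamma$ is invertible for all $M\ge M_0$ and all connections $A$.
\end{lemma}

\proof The anticommutator $Q_A\Gamma+\Gamma Q_A$ is a bundle map which involves $\nabla\psi$ but not $A$. If $C$ bounds it, then $\|R_Av\|^2\ge(M^2-CM)\|v\|^2$. Since $R_A$ has index zero, it is invertible. \qed

It remains to remove the dependence on $\psi$. Let $K,D,Q,R$ be the untwisted operators. Put
\[
c(g)=\tfrac12\bigl(\eta(D)+\dim_\C\ker D\bigr)-\tfrac18\eta(K).
\]
By \cite{APS}, along a path of metrics $c(g)$ changes by the complex spectral flow of $D+\varepsilon$, for small $\varepsilon>0$. On a ZHS it is an integer, the term $c(g,0)$ of \cite{lim}. Let $\SF$ denote real spectral flow, and define
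\begin{equation}
\nu=\lfloor2c(g)\rfloor+1-\SF(R,Q+\varepsilon).
\end{equation}
The kernel of $K$ has constant dimension, so the integer $\nu$ is constant along paths of metrics.

The \textit{index} of a non-degenerate balanced zero $x=(A,\Phi)$ is
\begin{equation}\label{index}
\iota(x)=\e(R_A,L_x)\,\e(\g)^{-\nu}\in\U(H_x).
\end{equation}

\begin{lemma}\label{welldef}
The element $\Ind_{H_x}^G\iota(x)$ depends only on the gauge orbit of $x$, and not on $M$ or $\psi$.
\end{lemma}

\proof A gauge transformation conjugates $R_A$ and $L_x$ simultaneously. Independence of $M$ follows from Lemma~\ref{mass}.

Let $\psi'$ be a second unit spinor. Then $q=j'j^{-1}$ is an isometry of $S$ commuting with $\rho$, so it is given by a map from $Y$ to the unit quaternions. Extending $q$ by the identity on forms, we have $\Gamma'=q\Gamma q^{-1}$. For large $M$ the estimate of Lemma~\ref{mass} shows that the segment from $R_A'$ to $qR_Aq^{-1}$ consists of invertible operators.

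Let $W$ be the multiplicity bundle of a complex irreducible of $H_x$ in $\ad P\otimes\C$. The spectral flow from $R_A$ to $qR_Aq^{-1}$ on this component is the index of the Dirac operator on $Y\times S^1$ twisted by $W\otimes_\C E_q$. Here $E_q$ is the $SU(2)$-bundle with clutching map $q$. Since $c_1(E_q)=0$ and $W$ is pulled back from $Y$, the index is $d\cdot{\rm rank}\,W$, where $d=\SF(R,R')$ is the untwisted index. Thus $\e(R_A,R_A')=\e(\g)^{-d}$. Since $\nu'=\nu+d$, (\ref{index}) is unchanged. \qed

Suppose $Y$ is a ZHS, $P$ is trivial and $D$ is invertible. Let $L^0_\Theta$ be the unperturbed operator at the trivial connection $\Theta$. Then $\e(R_\Theta,L^0_\Theta)=\e(\g)^{1-\SF(R,Q+\varepsilon)}$. So if $H_x$ consists of constant gauge transformations, the index takes the more familiar form
\begin{equation}\label{zhs}
\iota(x)=\e(L^0_\Theta,L_x)\,\e(\g)^{-2c(g)} .
\end{equation}

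\subsection{The Main Theorem}

\begin{theorem}\label{main}
Let $Y$ be a closed connected oriented 3-manifold with spin structure $\mathfrak s$. Let $G$ be a compact Lie group and $P\to Y$ a principal $G$-bundle. Non-degenerate admissible perturbations exist for every metric. For any such perturbation $\pi$ the set $\M_\pi$ is finite, and
\[
\Lambda_G(Y,\mathfrak s,P)=\sum_{[x]\in\M_\pi}\Ind_{H_x}^G\,\iota(x)\ \in\ \U(G)
\]
is independent of $\pi$, of the metric and of the inner product on $\g$.
\end{theorem}

Every coefficient of $\Lambda_G$ is thus an integer invariant of $(Y,\mathfrak s,P)$. Summing over the finitely many spin structures gives an invariant of $(Y,P)$.

Suppose $G$ is connected, with centre $Z$. If $H_x=Z$ then $\iota(x)=\pm1$ is the parity of a spectral flow. The coefficient of $[G/Z]$ in $\Lambda_G$ is therefore
\begin{equation}\label{tau}
\sum_{H_x=Z}\pm1\ +\sum_{H_x\ne Z}\bigl(\mbox{coefficient of $[H_x/Z]$ in $\iota(x)$}\bigr).
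\end{equation}
The first sum counts the irreducible perturbed flat connections and the irreducible balanced monopoles. The second consists of the counter-terms. For $G=SU(n)$ the bundle is trivial, and we denote (\ref{tau}) by $\tau_n(Y,\mathfrak s)$.

\section{Proof of Theorem~\protect\ref{main}}\label{proof}

Existence and finiteness were proved in \S\ref{basics}. We shall pass between two perturbations by changes each supported in one chart, so we begin in finite dimensions.

\subsection{Counting in Finite Dimensions}

\begin{lemma}\label{hopf}
Let $F$ be an orthogonal field on a representation $N$ of a compact Lie group $J$. Suppose that $F(n)=n$ outside a ball and that all zeros are non-degenerate. Then, summing over zero orbits,
\[
\sum\Ind_{J_n}^J\,\e(dF(n))=1 .
\]
\end{lemma}

\proof At a zero $n$ we have $dF(n)=0\oplus T$, where $T$ is invertible and $J_n$-symmetric on the slice $W=(\mathfrak jn)^\perp$. Join $T$ to a symmetric operator $T_1$ by a path $T_s$ of invertible $J_n$-symmetric operators. This is possible because every component of $GL(k,\R)$, $GL(k,\C)$ or $GL(k,{\bf H})$ contains a self-adjoint matrix. Then $\e(T_1)=\e(dF(n))$.

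Modulo vectors tangent to orbits, $F$ is given on the slice by $Tw+o(|w|)$. Since $Tw$ is orthogonal to $\mathfrak j_nw$, no field of this form is tangent to an orbit for small $w\ne0$. Change $F$ on shrinking shells so that it equals first $Tw$, then $T_sw$, and finally $T_1w$. Doing this at each zero gives an equivariant field $F'$ which is tangent to an orbit only at the zeros.

Near every orbit there is an invariant function which increases strictly along $F'$ away from the zeros. At a zero take $\ip{T_1w}{w}$. Elsewhere take the linear function on the slice given by the normal component of $F'$, which is fixed by the stabilizer. By compactness, for small $t>0$ the time $t$ map $f$ of $-F'$ fixes no point of $N/J$ other than the zero orbits.

Fix a closed subgroup $I$, and let $Z\subset N/J$ be the set of orbits whose stabilizer contains a conjugate of $I$. This is a closed semialgebraic cone, and $f$ maps a large ball in it into itself. By the Lefschetz-Hopf theorem \cite[VII.6]{dold} the fixed point indices of $f|_Z$ add up to $1$.

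Near a zero in $Z$, split $W=W^-\oplus W^+$ according to the sign of $T_1$. The map $f$ expands $W^-$ and contracts $W^+$. Deform its $W^+$-component linearly to zero; this preserves $Z$ and creates no fixed points. The index is then that of an expanding map on the cone $Z\cap(W^-/J_n)$. This is one minus the Euler characteristic of the link, which is the $\chi_c$ of the cone. Equivalently it is the sum of the coefficients in $\Ind\,\e(W^-)$ of those $[J/I']$ for which $I'$ contains a conjugate of $I$.

So for every $I$ these coefficients, in the sum of the lemma, add up to $1$. Descending induction over the finitely many orbit types shows that the sum is $[J/J]$. \qed

Now let $\hat H$ be a compact Lie group with a surjection onto $S^1$ whose kernel is $H$, and let $N$ be a representation of $\hat H$. Call $n\in N$ balanced if $\hat H_n\to S^1$ is onto. The next lemma is the reason that unbalanced zeros can be ignored.

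\begin{lemma}\label{fixed}
Let $F,F'$ be $\hat H$-orthogonal fields on $\{|n|<r\}$ which agree for $|n|\ge r_1$, where $r_1<r$. Suppose their balanced zeros are non-degenerate and none lies on $|n|=r_1$. Then the sum
\[
\sum\Ind_{H_n}^H\,\e(dF(n))\in\U(H)
\]
over balanced zero orbits with $|n|<r_1$ equals the same sum for $F'$.
\end{lemma}

\proof Using one radial cut-off, extend both fields to $N$ so that they equal the identity for $|n|\ge r$ and are unchanged near $\{|n|\le r_1\}$. Apply Lemma~\ref{dense} twice, to find one small $\sigma$ such that all zeros of $F+\sigma$ and of $F'+\sigma$ are non-degenerate. By stability this does not change the sums in question.

The two fields still agree for $|n|\ge r_1$. By Lemma~\ref{hopf} the sum of the terms $\chi_{\hat H}(\hat H\times_{\hat H_n}V^-)$, over all zero orbits in $|n|<r_1$, is the same for both. Restrict this identity to $H$. If $n$ is balanced then $\hat H\times_{\hat H_n}V^-=H\times_{H_n}V^-$, and the term becomes $\Ind_{H_n}^H\e(V^-)$. If not, the circle $\hat H/H$ acts on the space of $H$-orbits without fixed points, and the term becomes zero. \qed

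\subsection{The Index in a Chart}

\begin{lemma}\label{local}
Take a sufficiently small chart at a balanced zero $x$ of $\XX_{\pi_0}$, and put $H=H_x$. There is a unit $\kappa\in\U(H)$ with the following property. If $\pi$ is near $\pi_0$ and $y=x+n+w_\pi(n)$ is a non-degenerate balanced zero of $\XX_\pi$, then
\begin{equation}\label{localformula}
\iota(y)=\Res_{H_y}^H(\kappa)\,\e(dF_\pi(n)).
\end{equation}
\end{lemma}

\proof Put $v=y-x$, $h=d\XX_\pi(y)$ and $\delta_s=\delta_{x+sv}$ for $0\le s\le1$. Let $O=\h v\subset X$, and let $\Pi$ be the projection onto $\h=\ker\delta_0$. Put $\RR_s=\delta_s(\h^\perp)+O$. Then $\im\delta_s\subset\RR_s$ and $\RR_1=\im\delta_y$. The kernel of $h$ is $\RR_1$, and its range is orthogonal to $\RR_1$.

We have $O\perp\im\delta_0$. For $u\perp\h$ we also have $\|(\delta_s-\delta_0)u\|\le C\|v\|_{L^\infty}\|\delta_0u\|$. So in a small chart
\[
\ip{\delta_su+o}{\delta_1u+o}\ge\tfrac12\bigl(\|\delta_0u\|^2+\|o\|^2\bigr),\qquad u\perp\h,\ o\in O .
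\]
Hence no non-zero vector of $\RR_s$ is orthogonal to $\RR_1$, and vice versa.

For $\varepsilon>0$ put $\Pi_s=\Pi+s(1-\Pi)$ and
\[
T_s=\begin{pmatrix}-\Pi_s&\delta_s^*\\ \delta_s&h+(1-s)\varepsilon\,\pr_O\end{pmatrix}.
\]
Thus $T_1=L_y$. We claim that every $T_s$ is invertible. Let $(u,z)$ be in the kernel. The vector $p=\delta_su+(1-s)\varepsilon\,\pr_Oz$ lies in $\RR_s$ and equals $-hz$. So $p=0$ and $z\in\RR_1$. Since $\delta_s^*z=\Pi_su$,
\[
0=\ip{p}{z}=\ip{u}{\Pi_su}+(1-s)\varepsilon\|\pr_Oz\|^2 .
\]
It follows that $\Pi_su=0$, $\delta_s^*z=0$ and $(1-s)\pr_Oz=0$. So $z\perp\RR_s$, whence $z=0$. Finally $\delta_su=0$ and $u\perp\h$ give $u=0$. The index of $T_s$ is zero, so the claim follows.

Write $T_0=T+\varepsilon\,\pr_O$. The operator $T$ has kernel $O$ and range $O^\perp$. The projection $\pr_N$ is positive definite on $O$, since $\gamma n=0$ implies $\gamma v=0$. So for small $\varepsilon$ the segment from $T_0$ to $T+\varepsilon\,\pr_N$ consists of invertible operators.

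The Schur complement of $T$ on $N$ is $dF_\pi(n)$. Indeed, the first row of $T$ forces the $\V$-component into $X$, and the term $\delta_0u$ absorbs the part of the second row which lies in $\im\delta_0$.

Let $T^x$ be the operator $T$ formed with $(x,\pi_0)$ in place of $(y,\pi)$. Its compression to the orthogonal complement of $N$ is invertible, by the choice of $N$. Let $T^{\rm ref}$ be the direct sum of this compression and the identity of $N$. If the chart is small and $\pi$ is near $\pi_0$, the compressions stay invertible along the segment from $T^{\rm ref}$ to $T+\varepsilon\,\pr_N$. All these operators are $H_y$-symmetric, so (S1) and (S2) give
\[
\e(T^{\rm ref},L_y)=\e(dF_\pi(n)+\varepsilon)=\e(dF_\pi(n)).
\]
By Lemma~\ref{mass} we may replace the connection of $y$ by the connection $A$ of $x$ in the massive operator. So (\ref{localformula}) holds with $\kappa=\e(R_A,T^{\rm ref})\e(\g)^{-\nu}$. \qed

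\subsection{The Main Argument}\label{argument}

Write $\Lambda(\pi)$ for the sum in the theorem. By stability, Proposition~\ref{compact} and (S1), $\Lambda(\pi)$ is unchanged by small changes of a non-degenerate $\pi$.

\textit{Step 1. Let $\pi_0$ be any admissible perturbation. Then all non-degenerate perturbations near $\pi_0$ have the same $\Lambda$.}

Cover $\M_{\pi_0}$ by inner tubes $U_1',\dots,U_l'$ of charts to which Lemma~\ref{local} applies. Choose smooth invariant cut-offs $\beta_j$, each supported in the tube over $\frac34B_j$, with $\sum\beta_j=1$ near $\bigcup U_j'$. Given non-degenerate $\pi,\pi'$ near $\pi_0$, put
\[
\pi^{(k)}=\pi+\sum_{j\le k}\beta_j(\pi'-\pi),\qquad0\le k\le l .
\]
These are admissible and near $\pi_0$. We have $\pi^{(0)}=\pi$, and $\pi^{(l)}$ agrees with $\pi'$ near all balanced zeros of either. By repeated use of Proposition~\ref{abundance} and openness, one arbitrarily small $\sigma$ makes all the $\pi^{(k)}+\sigma$ non-degenerate.

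The perturbations $\pi^{(k-1)}+\sigma$ and $\pi^{(k)}+\sigma$ differ only on the support of $\beta_k$. In the $k$th chart their reduced fields agree for $|n|\ge\frac34r$. Choose $r_1$ between $\frac34r$ and $r$ avoiding the balanced zeros. By Lemma~\ref{local}, the zeros in this chart with $|n|<r_1$ contribute
\[
\Ind_H^G\Bigl(\kappa\sum\Ind_{H_n}^H\e(dF(n))\Bigr).
\]
By Lemma~\ref{fixed} this is the same for the two perturbations. Their other balanced zeros coincide and have the same indices. Hence $\Lambda(\pi)=\Lambda(\pi')$.

\textit{Step 2. $\Lambda$ is independent of the perturbation.}

Join two non-degenerate perturbations by a segment $\pi_t$. By Step 1 and Proposition~\ref{abundance}, each $t$ determines a value $\Lambda_t$. It is the common value of $\Lambda(\pi_t+\sigma)$ for uniformly $C^1$-small $\sigma$ making the sum non-degenerate. Fix $t_0$, and take the charts for $\pi_{t_0}$ so small that $d(\pi_1-\pi_0)$ is bounded on them. Then $\pi_t$ is near $\pi_{t_0}$ for $t$ close to $t_0$. So $\Lambda_t$ is locally constant, and hence constant.

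\textit{Step 3. $\Lambda$ is independent of the metric and inner product.}

Along a path of such data identify the spinor bundles. The $L^2$ products are then $\ip{b_t\cdot}{\cdot}$, for smooth positive automorphisms $b_t$ of $\V$ which commute with $\hat\G$. Let $\pi$ be non-degenerate for $t=t_0$, where we normalize $b_{t_0}=1$. Then $b_t^{-1}\pi$ is admissible at time $t$. The corresponding perturbed field, multiplied by $b_t$, is orthogonal for the product at $t_0$ and is $C^1$-close to $\XX_\pi$ near $\M_\pi$.

By stability and Proposition~\ref{compact}, for $t$ close to $t_0$ the balanced zeros are small deformations of those of $\XX_\pi$. Their indices are unchanged, by (S1), Lemma~\ref{mass} and the constancy of $\nu$. With Step 2, this shows that $\Lambda$ is locally constant along the path. Theorem~\ref{main} is proved. \qed

\section{The Invariant for $SU(n)$}\label{sun}

\subsection{The Counter-terms}

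Let $G=SU(n)$ and let $E$ be the rank $n$ bundle. The parallel endomorphisms of $E$ which commute with the components of $\Phi$ and their adjoints form a product of matrix algebras. Thus $H_x/Z=\bigl(\prod_iU(m_i)\bigr)/U(1)$ for some $\bm=(m_i)$. The irreducibles of $H_x$ in $\g$ are among $\R$, $\mathfrak{su}(m_i)$ and $\Hom(\C^{m_i},\C^{m_j})$. Therefore
\[
\iota(x)=\pm\,\e(V_\bm(a)),\qquad
V_\bm(a)=\sum_ia_{ii}\,\mathfrak u(m_i)+\sum_{i<j}a_{ij}\Hom(\C^{m_i},\C^{m_j}),
\]
where the symmetric integer matrix $a$ and the sign are read off from the spectral flows in (\ref{index}). The counter-term of $x$ in (\ref{tau}) is $\pm\omega_\bm(a)$, where $\omega_\bm(a)$ is the coefficient of $[H_x/Z]$ in $\e(V_\bm(a))$.

\begin{prop}\label{quiver}
For every symmetric integer matrix $a$, the series
\[
f_i=\prod_{\bm\ne0}(1-t^\bm)^{m_i\,\omega_\bm(a)}
\]
in the variables $t=(t_i)$ satisfy
\begin{equation}\label{functional}
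f_i=1-(-1)^{a_{ii}}\,t_i\prod_jf_j^{\,a_{ij}} .
\end{equation}
These equations determine all the $\omega_\bm(a)$.
\end{prop}

Equations of this form govern the Donaldson-Thomas invariants of quivers \cite{reineke}. The proof is a real version of the cell decomposition of framed quiver moduli.

\proof For fixed parities of the $a_{ii}$, each $\omega_\bm(a)$ is polynomial in $a$ by Lemma~\ref{unit}. So we may assume that all $a_{ij}\ge0$. A point of $V_\bm(a)$ is then a $*$-representation on $\bigoplus\C^{m_i}$, given by $a_{ii}$ Hermitian operators on $\C^{m_i}$ and $a_{ij}$ maps $\C^{m_i}\to\C^{m_j}$. The number $\omega_\bm$ is the $\chi_c$ of the space of irreducible ones up to unitary equivalence.

For ${\bf k}=(k_i)$ consider $*$-representations with $k_i$ marked vectors in the $i$th summand, such that the marked vectors generate. Let $f_{\bf k}$ be the generating series in $\bm$ of the $\chi_c$ of their spaces of equivalence classes.

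Decompose such a representation into isotypic parts. Consider an irreducible of dimension vector $\bm$ which occurs with multiplicity $l$, and put $d={\bf k}\cdot\bm$. The marked vectors give a surjection $\C^d\to\C^l$ modulo $U(l)$. This is a positive semidefinite form of rank $l$ on $\C^d$, and these forms make up a space with $\chi_c=(-1)^l\binom dl$. The sum over $l$ gives $(1-t^\bm)^d$. Macdonald's formula for labelled configurations of distinct points, applied to the spaces of irreducibles, now gives
\[
f_{\bf k}=\prod_\bm(1-t^\bm)^{({\bf k}\cdot\bm)\omega_\bm}=\prod_if_i^{k_i}.
\]

Next take a single marked vector $v$, in the $i$th summand. If $v=0$ the representation is zero. Otherwise split off $\C v$. The data then consist of the length of $v$, of $a_{ii}$ real diagonal entries, and of a $*$-representation on $v^\perp$ with $a_{ij}$ marked vectors in its $j$th summand. The vector $v$ generates exactly when these marked vectors generate. This gives (\ref{functional}).

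The equations determine the $f_i$ recursively, and the $f_i$ determine their exponents. \qed

For example, with one vertex and $a=-2c$ we find $\omega_2=c$ and $\omega_3=2c^2+c$.

\subsection{The Poincar\'e Sphere}

Let $I^*\subset SU(2)$ be the binary icosahedral group. Orient $\Sigma=I^*\backslash SU(2)$ so that $*d=-2$ on left-invariant 1-forms of the unit sphere.

\begin{prop}\label{poincare}
For every compact Lie group $G$,
\[
\sum_P\Lambda_G(\Sigma,P)=\e(\g)^{-2}\,\chi_G\bigl(\Hom(I^*,G)\bigr),
\]
the sum being over isomorphism classes of bundles. Put $\tau_1=1$ and
\[
\phi(z)^{-1}=(1-z)(1-z^2)^4(1-z^3)^6(1-z^4)^8(1-z^5)^5(1-z^6)^6 .
\]
Then $\sum_{d|n}d^2\tau_d(\Sigma)$ is half the coefficient of $z^n$ in $\phi(z)^{2n}$. In particular $\tau_n(\Sigma)>0$ for all $n$.
\end{prop}

\proof Take the round metric and $\pi=0$. By (\ref{weitz}) all zeros have $\Phi=0$, and $D_A$ is invertible for flat $A$. Since $I^*$ is finite, all the zeros are non-degenerate.

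Take $\psi$ left-invariant. On the universal cover $R_A$ and $L_x$ become untwisted left-invariant operators tensored with $\g$. They preserve the Peter-Weyl blocks $V_k^*\otimes(V_k\otimes\C^8)$, where $\dim V_k=k+1$, and act on the second factor. There $R_A$ has signature zero, as we see by letting $M\to\infty$.

We compute the signature of $L_x$ on the same factor from the standard spectra (see \cite{hitchin} for $D$).
\begin{itemize}
\item On coclosed 1-forms $*d$ has eigenvalue $-(k+2)$ with multiplicity $k+3$, and for $k\ge2$ eigenvalue $k$ with multiplicity $k-1$. Functions and exact forms contribute signature $0$ for $k\ge1$ and $-1$ for $k=0$. The total is $-4$ for every $k$.
\item The operator $D$ has eigenvalue $k+\frac32$ with multiplicity $k+2$, and $-k-\frac12$ with multiplicity $k$. It occurs twice, which gives $+4$.
\end{itemize}
So no block has spectral flow. Hence $\e(R_A,L_x)=1$ and $\nu=\lfloor2c(g)\rfloor$.

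Let $e^{\pm i\theta_h}$ be the eigenvalues of $h\in I^*$. Averaging the equivariant eta invariants of these spectra, as in \cite[II]{APS}, gives
\[
c(g)=\frac1{120}\sum_{h\ne1}\Bigl(\tfrac14\csc^2\tfrac{\theta_h}2+\tfrac18\cot^2\tfrac{\theta_h}2\Bigr).
\]
The elements of orders $2,3,4,5,6,10$ contribute $1,\frac{80}3,60,48,80,144$ to $\sum\csc^2$. So $c(g)=1$, and the first formula follows.

The irreducible representations of $I^*$ have dimensions $n_i=1,2,2,3,3,4,4,5,6$. For $G=SU(n)$ we therefore apply Proposition~\ref{quiver} with $a_{ij}=-2n_in_j$ and $t_i=t^{n_i}$. The series
\[
w=\prod_if_i^{-n_i}=\prod_n(1-t^n)^{-n\tau_n}
\]
satisfies $w=\phi(tw^2)$ by (\ref{functional}). By Lagrange inversion, $n$ times the coefficient of $t^n$ in $\log w$ is half the coefficient of $z^n$ in $\phi^{2n}$. Call this number $b_n$. From the product expansion of $w$ it equals $\sum_{d|n}d^2\tau_d$.

Since $\phi^2=1+2z+\cdots$ has non-negative coefficients, $b_{n+1}\ge2b_n$. M\"obius inversion gives $n^2\tau_n\ge b_n-\sum_{d<n}b_d>0$. \qed

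The first values are $b_2,\dots,b_5=13,118,1229,12776$, so $\tau_2,\dots,\tau_5=3,13,76,511$.

\subsection{Comparison with Lim's Invariant}

Let $Y$ be a ZHS. Besides $\Theta$, the reducible zeros in \cite{lim} are of two kinds. Those of Type I, written $x$, are irreducible $U(2)$-connections with zero spinor. Those of Type II, written $y$, are $U(1)$-monopoles. The invariant of \cite[Theorem 3.9]{lim} is
\begin{align*}
\tau&=\Lambda^*_\su+\sum_x\sgn(x)\,\SF^{\su,I}(x)+2\sigma,\\
\sigma&=\Lambda^*_\sw+\sum_x\sgn(x)\bigl(\SF^{\sw,I}(x)+2c\bigr)+\sum_y\sgn(y)\bigl(\SF^{\sw,II}(y)+c\bigr)+\binom c2 .
\end{align*}
The terms $\Lambda^*$ are signed counts of irreducibles. The integer $c$ is $c(g)$ plus the spectral flow from $D$ to the perturbed Dirac operator at $\Theta$. The $\SF$ are complex normal spectral flows from $\Theta$, with the kernel at $\Theta$ counted as positive. We take $\sgn$ to be the parity of the spectral flow from $L_\Theta$, which is the normalization obeying Lim's rule for bifurcating arcs \cite[Proposition 4.5]{lim}.

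Put $\lambda^{\su(2)}=\sum\sgn(x)$ and $\lambda^\sw=\sum\sgn(y)+c$. Up to universal signs these are twice Casson's invariant and Casson's invariant, respectively \cite{taubes,lim2}.

\begin{prop}\label{compare}
$\tau_3=\tau+2\lambda^{\su(2)}+2\lambda^\sw+(\lambda^\sw)^2$.
\end{prop}

\proof Choose Lim's two perturbations to agree on $U(2)$-connections. His $SU(3)$-perturbation, extended independently of $\Phi$, is admissible in our sense. Make it non-degenerate by a small change.

A balanced zero with $\Phi\ne0$ lies in a \textit{sector}. By this we mean the solution set of (\ref{balanced}) for a fixed grading of $E$, in consecutive degrees, with ranks $(2,1)$, $(1,2)$ or $(1,1,1)$. The field $\XX_\pi$ is tangent to each sector. After dividing the gauge group by $Z$, the first two sectors are $U(2)$-SW theories, exchanged by charge conjugation. The third is a $U(1)^2$-theory with one spinor for each factor.

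In a sector whose spinors lie in the representation $W$, give a zero $z$ the index $\e(L_\Theta,L_z)\e(W)^{-c}$, using the operators of that sector. On a ZHS this is ambiguous only at Type I zeros, and for these we fix representatives. Let $\sigma_{21},\sigma_{12},\sigma_{111}$ be the coefficients of the free orbit in the resulting three sums. We claim that
\begin{equation}\label{sectors}
\tau_3=\Lambda^*_\su+\sum_x\sgn(x)\bigl(\SF^{\su,I}(x)+2\bigr)+\sigma_{21}+\sigma_{12}+\sigma_{111}.
\end{equation}
Use (\ref{zhs}). The operator of a sector is a summand of the full operator with complex complement, so the signs agree. For a circle, the coefficient of the free orbit in $\e(\C)^{-s}$ is $s$. We check each kind of zero.
\begin{itemize}
\item A zero with stabilizer $Z$ and $\Phi\ne0$ lies in exactly one sector.
\item At a Type I zero the normal operator is the sum of a signature operator and the two Dirac operators of the first two sectors. The extra $2$ in (\ref{sectors}) is the complex dimension of the normal kernel at $\Theta$, which we count as negative.
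\item At a Type II zero, $E=E_1\oplus E_2\oplus E_3$ and $\Phi$ maps $E_2$ to $E_1$. With $E_2$ in degree $0$, the line $E_3$ may be placed in degree $-1$, $0$, $1$ or $2$. So the zero occurs once in each of the first two sectors and twice in the third. Its normal operator splits under $\hat H$ into the four corresponding normal operators.
\item At $\Theta$ we have $\omega_3=2c^2+c=2\binom{c+1}2+c^2$.
\end{itemize}
This proves (\ref{sectors}).

The argument of \S\ref{argument} uses only compactness and the formula (\ref{localformula}). It therefore applies to each sector, along any deformation in which the Type I zeros stay non-degenerate as connections, provided we carry their representatives along. Deform the inner product induced by $\mathfrak{su}(3)$ to the standard one; $\mu$ stays proper throughout. In the $U(2)$-sectors the spinor is twisted by $E'\otimes\det E'$, where $E'$ is Lim's bundle. On a ZHS this only multiplies the coclosed trace part of the connection by $3$, and we deform that factor to $1$. Finally deform the perturbations linearly: to Lim's in the $U(2)$-sectors, and to a product in the third.

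The product theory gives $\sigma_{111}=(\lambda^\sw)^2$. In the $U(2)$-theory our Type II spectral flow exceeds Lim's by $1$, the dimension of the normal kernel at $\Theta$. Also $\binom{c+1}2=\binom c2+c$. Hence $\sigma_{21}=\sigma_{12}=\sigma+\lambda^\sw$. Substituting in (\ref{sectors}) completes the proof. \qed

\end{document}
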